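\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks,linktocpage,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\BB}{\mathcal{B}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Pict}{\Pic^{\mathrm{top}}}

\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
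\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\newtheorem{question}[equation]{Question}
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem*{maincorollary*}{Main Corollary}

\title{Nil manifolds and rational real threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which closed orientable $3$-manifolds with geometry $\Sph^3$, $\Sph^2\times\R$, $\mathbb{E}^3$ or Nil are real loci of smooth projective rational threefolds fibred by rational curves. All of them are, except for three series of Nil manifolds singled out by a congruence on the Euler number. We deduce that infinitely many $3$-manifolds occur as real loci of smooth projective rationally connected threefolds, but only of threefolds that are irrational over $\C$.
\end{abstract}

\maketitle

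\tableofcontents

\section{Introduction}

\subsection{Nash and Comessatti}
In the paper where he constructed algebraic models of closed manifolds, J.~Nash asked whether a connected manifold always has a \emph{rational} model \cite[p.~421]{Nash}. We call a real variety rational if it is birational to a projective space over $\R$, and geometrically rational if this holds over $\C$. For smooth projective surfaces, the answer had been found much earlier by A.~Comessatti:

\begin{theorem}[\cite{Comessatti}]
\label{theorem:Comessatti}
For a closed connected orientable surface $M$, the following are equivalent:
\begin{enumerate}
\item $M$ is the real locus of a smooth projective rational surface;
\item $M$ is the real locus of a smooth projective geometrically rational surface;
\item $M$ is a sphere or a torus.
\end{enumerate}
\end{theorem}

Thus, in dimension two, the answer depends only on the geometry of $M$. We will show that in dimension three it also depends on a congruence.

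\subsection{Real threefolds}
Let $X$ be a smooth projective real threefold with orientable real locus. We say that $X$ is \emph{fibred by rational curves} if it has a morphism onto a real surface whose general fibre is a rational curve. J.~Koll\'ar developed the Minimal Model Program over $\R$ and used it to describe the components of $X(\R)$ for uniruled $X$, up to finitely many possibilities \cite{KollarII,KollarIII,KollarIV}. If $X$ is fibred by rational curves, then up to summands $\R\p^3$ and $\Sph^1\times\Sph^2$ each component is a Seifert manifold or a connected sum of lens spaces. J.~Huisman and F.~Mangolte proved that all orientable Seifert manifolds occur \cite{HM}.

When $X$ is also rationally connected, F.~Catanese and F.~Mangolte showed that the multiplicities $m_i$ of the Seifert fibres satisfy $\sum(1-1/m_i)\leqslant 2$, and that the base orbifold is never both orientable and hyperbolic \cite{CM1,CM2}. So the role of the sphere and the torus in Theorem~\ref{theorem:Comessatti} is played by the four geometries $\Sph^3$, $\Sph^2\times\R$, $\mathbb{E}^3$ and Nil. All spherical and flat manifolds, and some Nil manifolds, were realised as real components of rationally connected threefolds in \cite[\S10]{KollarIII}. We refer to \cite{Mangolte} for a survey.

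The restrictions just mentioned hold for rationally connected threefolds, so they do not distinguish the rational threefolds from the others.

\subsection{Odd Nil manifolds}
Let $M$ be an orientable Seifert manifold over the sphere whose multiplicities are
\begin{equation}
\label{equation:types}
(2,2,2,2),\qquad (2,4,4)\qquad\text{or}\qquad(2,3,6).
\end{equation}
Let $m$ be the largest multiplicity, and let $e\in\Q$ be the Euler number. The base orbifold is the quotient of a torus by $\Z/m$, and $M$ is covered by the circle bundle over this torus with Euler number $me$. The integer $me$ is always even.

\begin{definition}
We say that $M$ is an \emph{odd Nil manifold} if $me\equiv 2\pmod 4$.
\end{definition}

Such a manifold has $e\neq 0$. Hence it is a rational homology sphere with geometry Nil, and its Seifert fibration is unique \cite{Scott}.

\begin{example}
If $|p-6q|=6$, then $p/q$-surgery on the right-handed trefoil has multiplicities $(2,3,6)$ and Euler number $\pm p/36$, see \cite{Moser}. It is odd exactly when $8$ does not divide $p$. For instance, the slopes $12$ and $36/5$ give odd manifolds, and the slope $24/5$ does not.
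\end{example}

\subsection{Classification}
Our main result is the following analogue of Theorem~\ref{theorem:Comessatti}.

\begin{maintheorem*}
Let $M$ be a closed connected orientable $3$-manifold with geometry $\Sph^3$, $\Sph^2\times\R$, $\mathbb{E}^3$ or Nil. The following are equivalent:
\begin{enumerate}
\item $M$ is diffeomorphic to the real locus of a smooth projective rational threefold fibred by rational curves;
\item $M$ is diffeomorphic to the real locus of a smooth projective geometrically rational threefold fibred by rational curves;
\item $M$ is not an odd Nil manifold.
\end{enumerate}
Moreover, every odd Nil manifold is diffeomorphic to the real locus of a smooth projective rationally connected threefold fibred by rational curves.
\end{maintheorem*}

For two of the three series, we can drop the assumption on the fibration at the cost of finitely many exceptions.

\begin{maincorollary*}
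All but finitely many odd Nil manifolds $M$ with multiplicities $(2,4,4)$ or $(2,3,6)$ have the following property: there exist smooth projective rationally connected real threefolds whose real locus is diffeomorphic to $M$, and every such threefold is irrational over $\C$.
\end{maincorollary*}

Projectivity is essential here, since every closed connected $3$-manifold is the real locus of a smooth compact non-projective rational threefold \cite{KollarNash}.

The rational models are constructed in Sections~\ref{section:spherical} and~\ref{section:Euclidean}. As in \cite{KollarIII,HM}, they are finite quotients. The new point is that the Euler number of a conic bundle over a torus can be changed without changing its generic fibre, see Appendix~\ref{section:appendix}. In Section~\ref{section:odd} we study a conic bundle whose real locus is odd. A count of zeros modulo $2$ shows that it has no rational section over $\C$. The topology of the real locus then forces its complex discriminant curve $\Delta$ to satisfy $|2K+\Delta|\neq\varnothing$. We conclude by Shokurov's rationality criterion, recently proved by L.~Cavenaghi, L.~Katzarkov, D.~Pomerleano and Z.~Zhang \cite{CKPZ}.

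\section{Seifert fibrations and conic bundles}
\label{section:preliminaries}

\subsection{Circle bundles over orbifolds}
\label{subsection:orbifolds}
Let $B$ be a closed oriented $2$-orbifold with cone points $p_1,\ldots,p_k$ of orders $m_1,\ldots,m_k$, and let $p$ be a regular point. The group $\Pict(B)$ of topological complex orbifold line bundles is generated by $[p],[p_1],\ldots,[p_k]$, with the relations $m_i[p_i]=[p]$. The class
$$
c=n[p]+\sum n_i[p_i]
$$
has degree $n+\sum n_i/m_i$. The local groups act freely on its circle bundle if and only if each $n_i$ is prime to $m_i$. In that case the circle bundle is an orientable Seifert manifold with Euler number $\pm\deg c$. Every orientable Seifert fibration over $B$ arises in this way, and $c$ and $-c$ give the same fibration \cite{Scott}. If $B=Y/\Gamma$ for a surface $Y$ and a finite group $\Gamma$, then $\Pict(B)$ is the group of $\Gamma$-equivariant complex line bundles on $Y$.

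\subsection{Rational models}

\begin{definition}
A \emph{rational model} of a Seifert fibration of $M$ consists of a smooth projective rational real threefold $X$, a morphism $g$ from $X$ onto a projective surface whose general fibre is a rational curve, and a diffeomorphism $M\to X(\R)$ that takes the Seifert fibres to the non-empty fibres of $g\vert_{X(\R)}$.
\end{definition}

It is enough to construct such a model near $M$.

\begin{lemma}
\label{lemma:compactification}
Let $U$ be a smooth quasi-projective rational real threefold, and let $M$ be a compact connected component of $U(\R)$. Then $X(\R)=M$ for every smooth projective compactification $X$ of $U$.
\end{lemma}

\begin{proof}
The number of real components is a birational invariant of smooth projective varieties \cite[Theorem~3.4.12]{BCR}. So $X(\R)$ is connected, and $M$ is open and closed in it.
\end{proof}

Any morphism from $U$ to a projective surface extends to a suitable compactification. Below, $U$ will be the quotient of the free locus of a finite group action.

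\begin{lemma}
\label{lemma:cross-cap}
Suppose that all orientable Seifert fibrations over the sphere with multiplicities $m_1,\ldots,m_k$ have rational models. Then so do all orientable Seifert fibrations with these multiplicities over any non-orientable surface.
\end{lemma}

\begin{proof}
The latter are obtained from the former by repeating the following operation. One removes a fibred solid torus $D\times\Sph^1$ around a regular fibre, and glues in the circle bundle with orientable total space over the M\"obius band, so that the constant section over $\partial D$ extends.

Let $g\colon X\to S$ be a rational model. Choose $s\in g(X(\R))$ such that $S$ is smooth at $s$ and $g$ is a smooth conic bundle near $s$. Let $S'\to S$ be the blow-up of $s$, with exceptional curve $E$. In $X\times_SS'$, blow up the curve $E\times\{x\}$, where $x$ is a real point of $g^{-1}(s)$, and contract the strict transform of $E\times g^{-1}(s)$. We obtain a smooth rational threefold $X'\to S'$, which is analytically $\p(\OO\oplus\OO(E))$ near $E$. It is projective, because the strict transform of a $g$-ample divisor is ample on every fibre. The real part of $\OO(E)$ is the orientation bundle of the M\"obius band around $E(\R)$. Hence $X'(\R)$ is obtained from $X(\R)$ by the operation above.
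\end{proof}

\subsection{Real Minimal Model Program}
The \emph{topological normalisation} of a real locus with isolated singularities is obtained by separating the local sheets at each singular point. We will use the following results of Koll\'ar, numbered as in the arXiv versions of his papers.

\begin{theorem}[{\cite[1.2 and 1.8--1.11]{KollarII}}]
\label{theorem:MMP}
Let $X$ be a smooth projective real threefold with $X(\R)$ orientable, and let $X\dashrightarrow X^*$ be a run of the absolute or relative Minimal Model Program over $\R$. Then this map is regular along $X(\R)$, the threefold $X^*$ is terminal, and $K_{X^*}$ is Cartier along $X^*(\R)$. Apart from isolated points, the topological normalisation of $X^*(\R)$ is an orientable $3$-manifold. One obtains $X(\R)$ from it by taking connected sums of its components with each other and with copies of $\R\p^3$ and $\Sph^1\times\Sph^2$.
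\end{theorem}

\begin{theorem}
\label{theorem:Kollar}
In the notation of Theorem~\ref{theorem:MMP}, let $f\colon X^*\to S$ be a Mori fibre space. Let $M$ be a three-dimensional component of the topological normalisation of $X^*(\R)$ that is not a connected sum of lens spaces and copies of $\Sph^1\times\Sph^2$.
\begin{enumerate}
\item If $S$ is a curve, then $M$ or a double cover of $M$ is a torus bundle over a circle \cite[Theorem~1.3]{KollarIV}.
\item If $S$ is a surface, then there is a connected component $B^\circ$ of the complement of a finite set in $S(\R)$ such that $f$ is smooth over $B^\circ$, the real fibres over $B^\circ$ are circles, and their union is dense in $M$ \cite[proof of Theorem~2.1, and 3.5--3.7]{KollarIII}.
\item If $S$ is a surface and $s\in S(\R)$, then analytically near $s$ the map $f$ is the quotient of a conic bundle $Z\to\widetilde{S}$ by a finite cyclic group. Here $\widetilde{S}$ is a smooth germ and $Z$ has isolated singularities. If the group is non-trivial, it acts freely outside the preimage of one pair of conjugate non-real points of $f^{-1}(s)$ \cite[Corollary~4.3 and \S5]{KollarIII}.
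\end{enumerate}
\end{theorem}

\subsection{Standard conic bundles}
\label{subsection:standard}
Let $S$ be a smooth projective complex rational surface, and let $\alpha\in\Br(\C(S))$ be the class of a conic. Its residues define a double cover of its ramification curve $\Delta$, which is non-trivial over each component. We say that $\Delta$ is \emph{admissible} if it is nodal and the cover is branched exactly at the nodes. This can always be achieved by blowing up points of $\Delta$. If $\Delta$ is admissible and $\alpha\neq 0$, then $\Delta\neq 0$, and the conic is the generic fibre of a standard conic bundle over $S$ with discriminant $\Delta$, see \cite{AM} and \cite[\S3]{Prokhorov}.

A smooth rational component of an admissible curve meets the other components in at least two points. By adjunction, we get
\begin{equation}
\label{equation:adjoint}
(K_S+\Delta)\cdot C\geqslant 0\ \text{ for every component }C\subset\Delta,
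\qquad
|K_S+\Delta|\neq\varnothing\ \text{ if }\Delta\neq0.
\end{equation}

\begin{theorem}[{\cite[Theorem~A]{CKPZ}}]
\label{theorem:Shokurov}
A standard conic bundle over a smooth projective complex rational surface $S$ is irrational if its discriminant $\Delta$ satisfies $|2K_S+\Delta|\neq\varnothing$.
\end{theorem}

\section{Bases of positive Euler characteristic}
\label{section:spherical}

From now on, $T=\Sph^1\times\Sph^1$ denotes the anisotropic real algebraic torus of dimension two. We write real equations in complex coordinates.

\begin{lemma}
\label{lemma:lens}
Every orientable Seifert fibration over the sphere with at most two multiple fibres has a rational model.
\end{lemma}

\begin{proof}
The manifold is a union of two fibred solid tori. So it is $\Sph^2\times\Sph^1$ or $\Sph^3/\Pi$, where $\Pi\subset T(\R)$ is a finite group acting freely on $\Sph^3=\{|z_1|^2+|z_2|^2=1\}$. The fibres are the orbits of a circle in $T$ or $T/\Pi$, respectively, and the algebraic quotient by this circle is a fibration by rational curves. By Lemma~\ref{lemma:compactification}, it remains to check that the variety $\Sph^3/\Pi$ is rational.

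Put $h=|z_1|^2$. Over $\R(h)$, the variety $\Sph^3$ is the $T$-torsor induced from the torsor $(\sqrt{h},\sqrt{1-h})$ under $\{\pm1\}^2$. Therefore $\Sph^3/\Pi$ is induced from the same torsor through $\{\pm1\}^2\to T/\Pi$. The elements $(-1,1)$ and $(1,-1)$ have fixed points on $\Sph^3$, so they are not in $\Pi$. For a suitable isomorphism $T/\Pi\simeq T$, their images are either $(-1,1)$ and $(1,-1)$, or both $(-1,1)$. Accordingly, $\Sph^3/\Pi$ is birational to $\Sph^3$ or to $\{|w|^2=h(1-h)\}\times\Sph^1$. Both are rational.
\end{proof}

\begin{lemma}
\label{lemma:SO3}
If $\Gamma\subset\SO_3(\R)$ is a finite non-cyclic group, then the real variety $\SO_3/\Gamma$ is rational.
\end{lemma}

\begin{proof}
Let $\Gamma=\mathrm{D}_n\subset\mathrm{O}_2$ be dihedral of order $2n$. The base of the fibration $\SO_3/\mathrm{D}_n\to\SO_3/\mathrm{O}_2$ is open in $\p^2_\R$, and its generic fibre is open in a conic. If $n$ is even, then $\mathrm{D}_n$ is the stabiliser of a line in a two-dimensional representation of $\mathrm{O}_2$. So the fibration is birational to the projectivisation of a vector bundle. If $n$ is odd, the conics for $\mathrm{D}_1$ and $\mathrm{D}_n$ are related by a map of odd degree, so they are isomorphic. Finally, $\SO_3/\mathrm{D}_1$ is birational to the projectivised tangent bundle of the sphere.

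Let $\Gamma$ be octahedral or icosahedral. Then $\SO_3/\Gamma$ is the orbit of a real point in the projectivised space of harmonic cubics or sextics. Its closure is a real form of the smooth Fano threefold $V_5$ or $V_{22}$, respectively \cite{MU}. Such a form is rational if it has a real point \cite[Theorem~1.1]{KP1}.

Let $\Gamma$ be tetrahedral. Consider the complex quadric threefold $Q$ of traceless symmetric $3\times3$ matrices $[A]$ with $\operatorname{tr}A^2=0$. The stabiliser of $[A_0]=[\operatorname{diag}(1,\omega,\omega^2)]$, where $\omega=e^{2\pi i/3}$, is $\Gamma$. So $\SO_3/\Gamma$ embeds into the Weil restriction of $Q$. As $\overline{A}_0=A_0^2$, its closure becomes over $\C$ the graph of the map $[A]\mapsto[A^2]$ in $Q\times Q$. This graph is the blow-up of $Q$ along the rational normal quartic $\{A^2=0\}$, and complex conjugation exchanges its two contractions. Such a form is rational if it has a real point \cite[Theorem~1.2]{KP2}.
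\end{proof}

\begin{proposition}
\label{proposition:spherical}
Every orientable Seifert fibration over the sphere with $\sum(1-1/m_i)<2$ has a rational model.
\end{proposition}

\begin{proof}
By Lemma~\ref{lemma:lens}, we may assume that the base is $B=\p^1(\C)/\Gamma$ with $\Gamma\subset\SO_3(\R)$ non-cyclic. Then some $m_i$ is even. Hence $[p]$ is divisible by $2$ in $\Pict(B)$, and so is $[p_j]$ for every odd $m_j$. It follows that any two classes whose coefficients $n_i$ are prime to $m_i$ agree modulo $2\Pict(B)$. So our fibration is the circle bundle of $\mathcal{L}=\mathcal{T}\otimes\mathcal{N}^2$, where $\mathcal{T}$ is the tangent bundle.

Every class in $\Pict(B)$ is represented by a $\Gamma$-invariant divisor on $\p^1(\C)$. Thus we may take $\mathcal{N}$ holomorphic, with an invariant meromorphic section $s\neq0$. Equip all these bundles with their Fubini--Study metrics. Their unit circle bundles are real algebraic varieties fibred by conics over $\Sph^2$, and that of $\mathcal{T}$ is $\SO_3$. The map $\xi\mapsto\xi\otimes s^2/|s|^2$ is a $\Gamma$-equivariant birational map from $\SO_3$ to the circle bundle of $\mathcal{L}$. Now apply Lemmas~\ref{lemma:SO3} and~\ref{lemma:compactification}.
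\end{proof}

\section{Euclidean bases}
\label{section:Euclidean}

Let $m\in\{1,2,3,4,6\}$, and let $\Gamma\simeq\Z/m$ act on $T$ through $\mathrm{SL}_2(\Z)$. The orbifold $B=T(\R)/\Gamma$ is, respectively, the torus or the sphere with multiplicities $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$, $(2,3,6)$. Let $o\in T(\R)$ be the identity, let $K=\R(T)$, and let $\OO\subset K$ be the ring of functions regular along $T(\R)$.

\begin{definition}
\label{definition:algebra}
A \emph{$\Gamma$-algebra} is an Azumaya $\OO$-algebra $\A$ of rank $4$ with a compatible action of $\Gamma$, such that the real points of the associated conic bundle form a circle bundle over $T(\R)$ with a $\Gamma$-invariant orientation. We denote the class of this circle bundle by $c(\A)\in\Pict(B)$.
\end{definition}

By Proposition~\ref{proposition:twisting}, we can add $2d[o]$ to $c(\A)$ without changing the $\Gamma$-equivariant birational type of the conic bundle, provided that $d$ is even or $m$ is odd. The same holds with $o$ replaced by any other fixed point of $\Gamma$. We will apply this to two algebras.

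\subsection{First construction (the flat algebra)}
Let $\A_0=\mathrm{M}_2(\OO)$, where a generator of $\Gamma$ acts on $\mathrm{M}_2(\R)$ as conjugation by the rotation through $\pi/m$. Its conic bundle is $T\times\p^1_\R$, and $\Gamma$ acts freely on $\p^1(\R)$. The class $c_0=c(\A_0)$ has degree $0$.

The threefold $(T\times\p^1_\R)/\Gamma$ is rational. Indeed, its generic fibre over $\p^1_\R/\Gamma\simeq\p^1_\R$ is a two-dimensional algebraic torus, which is rational by \cite{Voskresenskii}.

\begin{proposition}
\label{proposition:even}
Let $M$ be an orientable Seifert manifold over the sphere with multiplicities \eqref{equation:types}.
\begin{enumerate}
\item If $M$ is not odd, then its fibration has a rational model.
\item In all cases, $M$ is the real locus of a smooth projective rationally connected threefold fibred by rational curves.
\end{enumerate}
\end{proposition}

\begin{proof}
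Let $c\in\Pict(B)$ be the class of $M$. Apart from $o$, the orbifold $B$ has at most one cone point of order greater than $2$, and that order is $3$ or $4$. After replacing $c$ by $-c$ if necessary, $c$ and $c_0$ therefore have the same local invariants at all cone points other than $o$. Hence
$$
c=c_0+n[o],\qquad n=\pm me.
$$
If $M$ is not odd, then $n=2d$ with $d$ even. Proposition~\ref{proposition:twisting} gives a $\Gamma$-algebra of class $c$ whose conic bundle is $\Gamma$-birational to $T\times\p^1_\R$. We take the quotient by $\Gamma$ and apply Lemma~\ref{lemma:compactification}. This proves (1).

For (2), apply the last assertion of Proposition~\ref{proposition:twisting} to $\OO^2$, with a generator of $\Gamma$ acting by the rotation through $2\pi/m$. We get a $\Gamma$-equivariant algebraic vector bundle $\mathcal{V}$ of rank $2$ near $T(\R)$ whose real part has class $c$. The involution $\iota\in\Gamma$ acts as $-1$ on the fibres of $\mathcal{V}$ over its real fixed points. So $\mathcal{V}^*$ is generated along $T(\R)$ by a finite-dimensional $\Gamma$-invariant space of sections on which $\iota$ acts as $-1$. Let $\ell_1,\ldots,\ell_r$ be an orthonormal basis of this space for an invariant inner product, and set
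$$
Z=\big\{\ell_1^2+\cdots+\ell_r^2=1\big\}\subset\mathcal{V}.
$$
After removing a closed subset without real points, we may assume that $Z$ is smooth and $\Gamma$ acts freely on it.

A real point of $U=Z/\Gamma$ comes from a point $z\in Z(\C)$ with $\overline{z}=\gamma z$ for some $\gamma\in\Gamma$, and then $\gamma^2=1$. If $\gamma=\iota$, all the numbers $\ell_j(z)$ are purely imaginary, which is impossible. Hence $U(\R)=Z(\R)/\Gamma=M$. This set is compact, and it is dense in the real locus of every smooth compactification $X$ of $U$. So $X(\R)=M$. We can choose $X$ to be fibred by rational curves over a compactification of $T/\Gamma$, and then $X$ is rationally connected by \cite{GHS}.
\end{proof}

\subsection{Second construction (the Hopf algebra)}
For $m=1$ and $m=3$, we also need circle bundles with odd Euler number over $T(\R)$. Take $m=3$, and write
$$
T=\{z_0z_1z_2=1\},\qquad \overline{z}_j=z_j^{-1},
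$$
with $\Gamma$ permuting the coordinates cyclically. Consider the ellipsoid
$$
H=\big\{|p|^2+|q|^2+\Re(pq)=1\big\}\subset\C^2=\R^4
$$
and its Hopf map $\rho=q/p$ to the Riemann sphere $\Sigma$. We view $\Sigma$ as a real surface, so that $\Sigma_\C=\p^1\times\p^1$ with coordinates $\rho,\overline{\rho}$. Then $H$ is a rational threefold, birational to the conic bundle
\begin{equation}
\label{equation:Hopf}
(1+\rho\overline{\rho})\,p\overline{p}+\tfrac12\big(\rho p^2+\overline{\rho}\,\overline{p}^2\big)=1
\end{equation}
over $\Sigma$. The discriminant curve of this bundle is the closure of $(\rho\overline{\rho})^2+\rho\overline{\rho}+1=0$, and has no real points. Let $\alpha\in\Br(\R(\Sigma))$ be the class of the generic fibre.

\begin{lemma}
\label{lemma:unramified}
There is an isomorphism $\R(\Sigma)\simeq K^\Gamma$ such that the image $\alpha_K$ of $\alpha$ in $\Br(K)$ lies in $\Br(T)$.
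\end{lemma}

\begin{proof}
Put $a=\sum\omega^jz_j$, $b=\sum\omega^{-j}z_j$ and $c=\sum z_j$, where $\omega=e^{2\pi i/3}$. From $z_0z_1z_2=1$ and $\overline{z}_j=z_{j+1}z_{j+2}$ we get
$$
a^3+b^3+c^3-3abc=27,\qquad 3\overline{a}=a^2-bc,\qquad 3\overline{b}=b^2-ac.
$$
Define a $\Gamma$-invariant rational map $T\dashrightarrow\Sigma$ by $\rho=\overline{b}/a$. Set $u=3\rho$ and $v=3/\overline{\rho}$. Then $c+u=b^2/a$ and $c+v=a^2/b$, so
$$
ab=(c+u)(c+v),\qquad a^3=(c+u)(c+v)^2,\qquad b^3=(c+u)^2(c+v).
$$
Substituting these into the cubic relation gives
\begin{equation}
\label{equation:uv}
c\,(u^2+uv+v^2)+uv(u+v)=27.
\end{equation}
Thus $c$, $ab$ and $a^3$ lie in $\C(u,v)$. So our map has degree at most $3$, and it identifies $\R(\Sigma)$ with $K^\Gamma$.

By purity, it remains to show that $\alpha_K$ is unramified along every prime divisor $D\subset T_\C$. This is clear unless $D$ maps into the discriminant curve. That curve is given by $u^2+uv+v^2=0$, and its only point at infinity is $(\infty,\infty)$.

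Suppose that $u$ and $v$ are regular along $D$. Then \eqref{equation:uv} gives $uv(u+v)=27$ on $D$. So $D$ is contracted to a non-real point with $uv\neq0$, and in particular $D\neq\overline{D}$. The conic \eqref{equation:Hopf} over this point is a pair of distinct lines. By Hensel's lemma, $\alpha_K$ vanishes over the completion of $K$ along $D$. Finally, $D$ cannot map to $(\infty,\infty)$. Indeed, the automorphism $z_j\mapsto z_j^{-1}$ replaces $\rho$ by $1/\rho$, so it would take $D$ to a divisor that maps to $(0,0)$.
\end{proof}

\begin{lemma}
\label{lemma:Hopf}
There is a $\Gamma$-algebra $\A_1$ whose circle bundle over $T(\R)$ has odd Euler number, and such that both its conic bundle and the quotient of that conic bundle by $\Gamma$ are rational.
\end{lemma}

\begin{proof}
Suppose that an Azumaya algebra is split at all real points. The obstruction to lifting its real part to a real vector bundle is a class $w$ in the second cohomology of the real locus with coefficients in $\Z/2$. It depends only on the Brauer class. For the unit conic bundle of a Euclidean plane bundle $F$, it equals $w_2(F)$. In particular, for an oriented circle bundle it is the Euler class modulo $2$.

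The Hopf fibration has Euler number $\pm1$, so $\alpha\neq0$. Since $[K:K^\Gamma]=3$, we also have $\alpha_K\neq0$. Next, $\Pic(T_\C)=0$, and complex conjugation acts as $-1$ on the characters of $T$. Hence the kernel of $\Br(T)\to\Br(T_\C)\simeq\Q/\Z$ is $H^2(\Gal(\C/\R),\C[T]^*)=\Br(\R)$. It follows that $\alpha_K$ is the only class of order $2$ in $\Br(T)$ that vanishes at the real points.

Let $L_1$ and $L_2$ be the M\"obius line bundles of the two factors of $\Sph^1\times\Sph^1$, with their non-degenerate positive quadratic forms. The bundle $F=L_2\oplus(L_1\otimes L_2)$ has $w_2(F)\neq0$. So its unit conic bundle has class $\alpha_K$, and $w(\alpha_K)\neq0$. In rational coordinates $s,t$ on the two circles, this conic bundle is birational to
$$
x^2+(1+s^2)y^2=1+t^2.
$$
This is a quadric surface with a rational point over $\R(s)$, so it is a rational threefold.

The extension $\OO^\Gamma\subset\OO$ has odd degree and is \'etale in codimension one. By Lemma~\ref{lemma:unramified}, the class $\alpha$ is therefore unramified at all primes of height one of $\OO^\Gamma$. Choose a maximal $\OO^\Gamma$-order in the quaternion algebra of class $\alpha$, and let $\A_1$ be the reflexive hull of its extension to $\OO$. As $\OO$ is regular of dimension two, $\A_1$ is projective. It is Azumaya in codimension one, hence everywhere. Its circle bundle is orientable, because $\Gamma$ fixes no non-zero class in $H^1(T(\R),\Z/2)$, and $\Gamma$ preserves the orientation because it has odd order. The Euler number is odd since $w(\alpha_K)\neq0$. The quotient of the conic bundle by $\Gamma$ is birational to $H$.
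\end{proof}

\begin{proposition}
\label{proposition:odd-order}
Every orientable circle bundle over the torus, and every orientable Seifert fibration over the sphere with multiplicities $(3,3,3)$, has a rational model.
\end{proposition}

\begin{proof}
Here $m=1$ or $m=3$. In the first case, we forget the group action on $\A_1$. Let $c$ be the class of the fibration. Choose $\A\in\{\A_0,\A_1\}$ such that $c-c(\A)$ has even degree on $T(\R)$. If $m=1$, then $c-c(\A)$ is an even multiple of $[o]$. If $m=3$, then
$$
c-c(\A)=n_1[p_1]+n_2[p_2]+n_3[p_3]
$$
with $n_1+n_2+n_3$ even, and the relations $3[p_i]=3[p_j]$ allow us to make all $n_i$ even. Now apply Proposition~\ref{proposition:twisting} at each fixed point, take the quotient by $\Gamma$, and use Lemma~\ref{lemma:compactification}.
\end{proof}

\section{Conic bundles with odd real locus}
\label{section:odd}

Let $M$ be an orientable Seifert manifold over the sphere with multiplicities \eqref{equation:types} and $e\neq0$. Let $X$ be a smooth projective rationally connected real threefold with $X(\R)\simeq M$. Suppose that a run of the Minimal Model Program $X\dashrightarrow X^*$ ends with a Mori fibre space $f\colon X^*\to S$ over a surface. In this section we prove

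\begin{theorem}
\label{theorem:odd}
If $M$ is odd, then $X_\C$ is irrational.
\end{theorem}

The surface $S$ is geometrically rational. Since $M$ is irreducible with infinite fundamental group, Theorem~\ref{theorem:MMP} shows that it is a component of the topological normalisation of $X^*(\R)$. Let $B^\circ$ be as in Theorem~\ref{theorem:Kollar}(2), and let $B$ be its closure. Let $\alpha\in\Br(\C(S))$ be the class of the generic fibre of $f_\C$. We denote complex conjugation by $\sigma$.

\subsection{Fibres over the real locus}

\begin{lemma}
\label{lemma:local}
Near every $s\in B$, the map $f$ is real analytically isomorphic to
\begin{equation}
\label{equation:normal-form}
\big(\{x^2+y^2=z^2\}\times\mathbb{A}^2\big)\big/(\Z/r)\longrightarrow\mathbb{A}^2\big/(\Z/r)
\end{equation}
for some $r\geqslant1$, where $\Z/r$ acts by faithful rotations on $(x,y)$ and on $\mathbb{A}^2$.
\end{lemma}

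\begin{proof}
Let $Z\to\widetilde{S}$ be the conic bundle from Theorem~\ref{theorem:Kollar}(3), with group $\Z/r$. Away from the origin, $\widetilde{S}$ is the universal cover of a punctured neighbourhood of $s$. So $\sigma$ lifts to $\widetilde{S}$ and to $Z$, and we choose the lift that fixes a point over $B^\circ$.

Let $D$ be a small closed disc in $\widetilde{S}(\R)$, and let $N\subset Z(\R)$ be its preimage. The fibres over $D\setminus\{0\}$ are smooth conics with real points. The map $Z(\R)\to X^*(\R)$ is a local homeomorphism. Hence the topological normalisation $\overline{N}$ of $N$ is an orientable $3$-manifold, and $\partial N$ is a torus. We claim that the central fibre $Z_0$ is smooth. There are three cases to exclude. We write $t$ for a point of $D$.

Suppose that $Z_0$ is a pair of conjugate lines. Then $Z_0(\R)$ is a point, and $N$ is a cone over the torus $\partial N$. This is impossible.

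Suppose that $Z_0$ is a pair of real lines. Its node is a real point fixed by $\Z/r$, so $r=1$. Near the node, $X^*$ is given by $xy=\varphi(t)$, where $\varphi>0$ on $D\setminus\{0\}$. The real locus has two local sheets, $\{x,y\geqslant0\}$ and $\{x,y\leqslant0\}$. They meet only at the node, and both belong to $M$. For general $t_0$ and $\lambda$, the analytic arc
$$
t=\tau t_0,\qquad x=\lambda\tau,\qquad y=\varphi(\tau t_0)/(\lambda\tau)
$$
passes from one sheet to the other, and it lifts to $X(\R)$ because $X$ is proper. Close it up by a path in $M$ that avoids the singular points and the indeterminacy locus of $X^*\dashrightarrow X$, which has dimension at most one. The resulting loop crosses the node once, so it has infinite order in $H_1(X^*(\R),\Z)$. It is also the image of a loop under the continuous map $X(\R)\to X^*(\R)$. This contradicts $H_1(M,\Q)=0$.

Suppose that $Z_0$ is a double line. Then $Z$ is given by $x^2=q_t(y,z)$, where $q_t$ is a binary quadratic form and $q_0=0$. Fix a general real vector $v$. Since $Z$ has isolated singularities, the function $t\mapsto q_t(v)$ has non-zero differential at $0$. So it has exactly two zeros on $\partial D$, and it changes sign there. In particular, $q_t$ is indefinite for $t\in\partial D$. The two endpoints of the arc $\{q_t\geqslant0\}\subset\p^1(\R)$ define homotopic maps $\partial D\to\p^1(\R)$, of some degree $\kappa$. Each takes the value $[v]$ at least $|\kappa|$ times, so $|\kappa|\leqslant1$.

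The projection $[y:z]\colon N\to\p^1(\R)$ is a homotopy equivalence, since $N$ retracts onto $Z_0(\R)$. If $\kappa=0$, then the map $H_1(\partial N,\Q)\to H_1(N,\Q)$ is zero. But $H_1(\partial N,\Q)\to H_1(\overline{N},\Q)$ has rank one by Poincar\'e duality, and $H_1(\overline{N},\Q)\to H_1(N,\Q)$ is injective. So $\kappa=\pm1$. Diagonalise $q_t=y_1^2-z_1^2$ continuously along $\partial D$. After one turn, $(y_1,z_1)$ is replaced by $(-y_1,-z_1)$. The real fibre is the unit circle in the coordinates $(x/y_1,z_1/y_1)$, so the monodromy is a reflection. Then $\partial N$ is a Klein bottle, a contradiction.

Thus $Z_0$ is smooth. If $r>1$, the group acts faithfully on $Z_0$, and its two fixed points are exchanged by $\sigma$. Hence it commutes with $\sigma$. It acts freely on $Z_0(\R)$ and on $D\setminus\{0\}$, and linearising the action gives \eqref{equation:normal-form}.
\end{proof}

So $M$ is a connected component of $X^*(\R)$, and $f\colon M\to B$ is its unique Seifert fibration. Let $p_1,\ldots,p_k\in B$ be the cone points, and let $m_1,\ldots,m_k$ be their orders. If $m_i$ is even, then $S(\R)$ consists near $p_i$ of two cones, the images of $\R^2$ and $i\R^2$ in \eqref{equation:normal-form}. There are no real points of $X^*$ over the second cone outside its vertex, so only the first cone lies in $B$.

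The bundle \eqref{equation:normal-form} has a complex section. Hence $\alpha$ is unramified along every curve that meets $B$, and along the exceptional curves over the points $p_i$. We now modify $S$ and $X^*$ over $\R$, away from $B$ and its preimage, keeping them projective and keeping their names, so that:
\begin{itemize}
\item $S$ is smooth outside $p_1,\ldots,p_k$;
\item the ramification curve $\Delta$ of $\alpha$ is admissible and disjoint from $B$;
\item $X^*$ is smooth outside the non-real cyclic quotient points $P_i,\overline{P}_i\in f^{-1}(p_i)$.
\end{itemize}
A resolution of $X^*$ has the same real locus as $X^*$ and is birational to $X$. So $X^*(\R)$ is connected, that is, $X^*(\R)=M$.

\begin{lemma}
\label{lemma:B}
The set $\Delta(\R)$ is finite, and $[B]=0$ in $H_2(S(\C),\Q)$.
\end{lemma}

\begin{proof}
Suppose that $\Delta(\R)$ contains an arc. Near a general point of the arc, the generic conic can be written as $ax^2+by^2=\delta z^2$, where $a$ and $b$ are units and $\delta$ is a local equation of $\Delta$. This conic has real points on at least one side of the arc. That contradicts $f(X^*(\R))=B$.

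For the second assertion we use the Hodge index theorem, as in the classical proof of Theorem~\ref{theorem:Comessatti}. Multiplication by $i$ identifies the tangent and normal bundles of the orbifold $B$, so $[B]^2=-\chi^{\mathrm{orb}}(B)=0$. The class $[B]$ is $\sigma$-invariant, while an ample class is anti-invariant, so they are orthogonal. All of $H^2(S(\C),\Q)$ is algebraic, so the orthogonal complement of an ample class is negative definite. Therefore $[B]=0$.
\end{proof}

\subsection{Parity of the Euler number}
Call a cone point $p_i$ \emph{special} if $m/m_i$ is odd. Note that $m_i$ is then even.

\begin{lemma}
\label{lemma:L}
There is a real orbifold line bundle $L$ on $S$, of finite order, such that a generator of the local group at $p_i$ acts on its fibre as $-1$ if $p_i$ is special, and trivially otherwise.
\end{lemma}

\begin{proof}
Let $S^\circ$ be the smooth locus of $S$. Since $S_\C$ is rational with quotient singularities, we have $\Pic(S^\circ_\C)=H^2(S^\circ(\C),\Z)$. The closed oriented submanifold $B\cap S^\circ$ defines a class $\beta$ in this group, which is torsion by Lemma~\ref{lemma:B}. In the link of $p_i$, the surface $B$ cuts out a circle that generates the first homology group $\Z/m_i$. So $\beta$ generates each local class group.

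The class $m\beta$ is Cartier and torsion, hence zero. Put $L=(m/2)\beta$. Complex conjugation sends $\beta$ to $\pm\beta$, so it fixes $L$. As $S^\circ$ has real points and no non-constant units, $L$ is defined over $\R$. Its class in $\Z/m_i$ is killed by $2$, and is non-zero exactly when $m/m_i$ is odd.
\end{proof}

\begin{proposition}
\label{proposition:parity}
If $\alpha=0$, then $me\equiv0\pmod4$.
\end{proposition}

\begin{proof}
The map $f_\C$ has a rational section. Its closure defines an orbifold line bundle $\mathcal{F}$ on $X^*_\C$ of degree one on the fibres. Let $\overline{\mathcal{F}}$ be the bundle defined by the conjugate section. We compute the number
$$
\nu=\int_Mw_1(f^*L)\cup c_1(\mathcal{F})\in\Z/2
$$
in two ways.

\smallskip\noindent\emph{Step 1: $\nu\equiv me/2$.}
The manifold $M$ divides the complex locus $f^{-1}(B)$ into two orbifold disc bundles over $B$. Choose a section $s_+$ of the first one, and let $s_-=\sigma\circ s_+$. Then $[s_+]-[s_-]$ is rationally homologous to $\pm e$ times a complex fibre. So
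$$
\deg s_+^*\mathcal{F}-\deg s_-^*\mathcal{F}=\pm e.
$$
Since $\sigma^*c_1(\mathcal{F})=-c_1(\overline{\mathcal{F}})$, we have $\deg s_-^*\mathcal{F}=-\deg s_+^*\overline{\mathcal{F}}$. The bundle $\mathcal{F}\otimes\overline{\mathcal{F}}{}^{-1}$ is given by a vertical divisor. Over a neighbourhood of $B$, this divisor is the pull-back of a Weil divisor on $S_\C$, which has degree zero on $B$ by Lemma~\ref{lemma:B}. Hence $\deg s_+^*\overline{\mathcal{F}}=\deg s_+^*\mathcal{F}$, and $\deg s_+^*\mathcal{F}=\pm e/2$.

Write $s_+^*\mathcal{F}=n[p]+\sum n_i[p_i]$ in $\Pict(B)$. The closed disc bundle retracts onto $s_+$, so $\mathcal{F}\vert_M$ is the pull-back of $s_+^*\mathcal{F}$. Thus $c_1(\mathcal{F})\vert_M$ is dual to $nC+\sum n_iC_i$, where $C$ is a regular Seifert fibre and $C_i$ is the fibre over $p_i$. The class $w_1(f^*L)$ vanishes on $C$, and it is non-zero on $C_i$ exactly when $p_i$ is special. Therefore, modulo $2$,
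$$
\nu\equiv\sum_{p_i\text{ special}}n_i\equiv mn+\sum_i\frac{m}{m_i}\,n_i=m\deg s_+^*\mathcal{F}=\pm\frac{me}{2}.
$$

\smallskip\noindent\emph{Step 2: $\nu=0$.}
The orbifold bundle $\mathcal{W}=f^*L\oplus\mathcal{F}\oplus\overline{\mathcal{F}}$ has rank $3$ and carries an antilinear lift of $\sigma$. Its real part over $M$ is the sum of the real line bundle $f^*L$ and the plane bundle underlying $\mathcal{F}\vert_M$. So $\nu$ is the top Stiefel--Whitney number of this real part. On the other hand, $\int c_3(\mathcal{W})=0$ because $L$ has finite order.

We construct a smooth $\sigma$-equivariant section of $\mathcal{W}$ with isolated zeros. The group $\Z/m_i$ acts on orbifold coordinates $\xi_1,\xi_2,\xi_3$ at $P_i$ with weights prime to $m_i$. So near $P_i$ we can take the section
$$
\big(\xi_1^{a_i},\xi_2^{b_i},\xi_3^{c_i}\big)
$$
for suitable positive integers $a_i,b_i,c_i$, with $a_i=m_i/2$ if $p_i$ is special and $a_i=m_i$ otherwise. Near $\overline{P}_i$ we take the conjugate section. Over $M$ we take a transverse section of the real part, and extend it equivariantly so that its derivative at each zero is complex linear. Since $\sigma$ acts freely outside $M$, we can extend these choices to an equivariant section whose remaining zeros are non-degenerate.

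These remaining zeros come in conjugate pairs of equal index. The pair $P_i,\overline{P}_i$ contributes $2a_ib_ic_i/m_i$ to $\int c_3(\mathcal{W})$. This is even if $p_i$ is not special, and it equals $b_ic_i$ if $p_i$ is special. Consider the second case, in which $m_i$ is even. In the chart \eqref{equation:normal-form}, the bundle $\mathcal{F}$ has degree one on the central conic, so its weights at $P_i$ and $\overline{P}_i$ differ by a unit of $\Z/m_i$. They therefore have opposite parity. Up to sign, the weight of $\mathcal{F}$ at $\overline{P}_i$ is the weight of $\overline{\mathcal{F}}$ at $P_i$. Hence $b_ic_i$ is even.

It follows that the number of zeros on $M$ is even, that is, $\nu=0$.
\end{proof}

\subsection{The discriminant curve}

\begin{proposition}
\label{proposition:discriminant}
If $\alpha\neq0$, then $X_\C$ is birational to a standard conic bundle whose discriminant satisfies $|2K+\Delta|\neq\varnothing$.
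\end{proposition}

\begin{proof}
The singular points of $S$ are Du Val and lie outside $\Delta$. So $\Delta\neq0$ is a Cartier divisor, and \eqref{equation:adjoint} holds on $S$. As is usual for conic bundles (see \cite{Prokhorov}), we run the Minimal Model Program for the pair $(S,\frac12\Delta)$, but we do it over $\R$.

By \eqref{equation:adjoint}, every extremal ray that is negative on $2K_S+\Delta$ is negative on $K_S$. According to \cite[Theorem~9.6]{KollarIII} (see also \cite[Theorem~2.6]{KollarIV}), its contraction is of one of three kinds.

\smallskip\noindent\emph{Birational contractions.}
Such a contraction is inverse to a weighted blow-up with weights $(1,n)$ of a smooth real point, or of a pair of conjugate smooth points. If $n\geqslant2$, each exceptional curve passes through a singular point $xy=z^n$, which must be one of the $p_i$. The point $p_i$ has equation $x^2+y^2=z^{m_i}$, so $n=m_i=2$. Then the real locus of the exceptional curve joins the two cones at $p_i$ inside the smooth locus. This is impossible, because only one of them lies in $B$.

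So we contract a real $(-1)$-curve, or two disjoint conjugate $(-1)$-curves, in the smooth locus. They are disjoint from $B$, since the real locus of a real $(-1)$-curve is one-sided and $B$ is orientable. Each contracted curve $E$ has $\Delta\cdot E\leqslant1$. Thus either $E\not\subset\Delta$ and $E$ meets $\Delta$ transversally in at most one point, or $E\subset\Delta$ and $E$ meets the other components in exactly two points. In both cases the image of $\Delta$ is admissible. All the properties of $(S,\Delta,B)$ obtained above, including Lemma~\ref{lemma:B}, are preserved.

\smallskip\noindent\emph{Conic bundles.}
Suppose that $S\to\p^1_\R$ is an extremal conic bundle with fibre $F$ and $\Delta\cdot F\leqslant3$. Each $p_i$ either lies on a double line, or is the only real point of a fibre formed by two conjugate lines. The second case cannot hold for all $i$. Otherwise the connected set $B\setminus\{p_1,\ldots,p_k\}$ would map into one of the $k\geqslant3$ arcs into which the images of the $p_i$ divide $\p^1(\R)$, and the closure of this arc contains only two of these images.

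So $F\equiv2\ell$ for a real line $\ell$. As $\Delta(\R)$ is finite, a local equation of $\Delta$ does not change sign on $S(\R)$, and $\Delta\cdot\ell$ is even. Thus $4$ divides $\Delta\cdot F$, which gives $\Delta\cdot F=0$. Then $\Delta$ is a union of trees of smooth rational curves, contradicting \eqref{equation:adjoint}.

\smallskip\noindent\emph{Del Pezzo surfaces.}
Suppose that $S$ has Picard rank one over $\R$ and $-(2K_S+\Delta)$ is ample. The Cartier divisor $K_S+\Delta$ is effective. If it were non-zero, $S$ would be a plane or a quadric by \cite[Lemma~2.7]{KollarIV}. But $S$ has at least three singular points, so $K_S+\Delta\sim0$.

Let $\Omega$ be a real rational $2$-form with divisor $-\Delta$. Since $\Delta(\R)$ is finite, $\Omega$ orients the smooth part of $S(\R)$. So it makes both $B$ and the closure $B'$ of $S(\R)\setminus B$ into $2$-cycles. They meet exactly at the points $p_i$ with $m_i$ even. At such a point, choose real orbifold coordinates $t_1,t_2$ with $\Omega=dt_1\wedge dt_2$ at the origin. Then $B$ and $B'$ lift to $\R^2$ and $i\R^2$, both oriented by $dt_1\wedge dt_2$. So the local intersection number is $\epsilon/m_i$, with a sign $\epsilon$ that does not depend on $i$. Hence $[B]\cdot[B']\neq0$, contradicting Lemma~\ref{lemma:B}.

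\smallskip
The program therefore ends with a surface on which $2K+\Delta$ is nef, and the same holds on its minimal resolution. There $K+\Delta$ is effective. It is non-zero, since otherwise $2K+\Delta\sim-\Delta$ would be nef. So $h^2(2K+\Delta)=h^0(-K-\Delta)=0$, and the Riemann--Roch formula gives
$$
h^0(2K+\Delta)\geqslant1+\tfrac12(2K+\Delta)\cdot(K+\Delta)\geqslant1.
$$
By Section~\ref{subsection:standard}, $X_\C$ is birational to a standard conic bundle over this surface with discriminant $\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:odd}]
If $M$ is odd, then $\alpha\neq0$ by Proposition~\ref{proposition:parity}. So $X_\C$ is irrational by Proposition~\ref{proposition:discriminant} and Theorem~\ref{theorem:Shokurov}.
\end{proof}

\section{Classification}

\subsection{Proof of Main Theorem: existence}
Suppose that $M$ has one of the four geometries and is not odd. Then $M$ has a Seifert fibration whose base orbifold has non-negative Euler characteristic \cite{Scott}.

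If the base is orientable, a rational model is given by Proposition~\ref{proposition:spherical}, \ref{proposition:even}(1) or \ref{proposition:odd-order}. If it is non-orientable, then it has at most two cone points, and we apply Lemmas~\ref{lemma:lens} and~\ref{lemma:cross-cap}. This proves that (3) implies (1). The last assertion of the theorem is Proposition~\ref{proposition:even}(2).

\begin{remark}
Lemma~\ref{lemma:cross-cap} also gives rational models for all orientable Seifert manifolds over any non-orientable surface whose multiplicities satisfy $\sum(1-1/m_i)<2$ or equal $(3,3,3)$. Most of these have a hyperbolic base orbifold.
\end{remark}

\subsection{Proof of Main Theorem: non-existence}
Clearly, (1) implies (2). Let $X$ be as in (2), and suppose that $M$ is odd. The Minimal Model Program for $X$ over the base of its fibration ends with a Mori fibre space over a surface. By Theorem~\ref{theorem:odd}, $X_\C$ is irrational, a contradiction. So (2) implies (3). \qed

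\section{Proof of the Main Corollary}

The existence statement is part of the Main Theorem. Let $M$ be an odd Nil manifold with multiplicities $(2,4,4)$ or $(2,3,6)$, and let $X$ be a smooth projective geometrically rational threefold with $X(\R)\simeq M$. The Minimal Model Program over $\R$ gives a Mori fibre space $X^*\to S$. By Theorem~\ref{theorem:MMP}, $M$ is a component of the topological normalisation of $X^*(\R)$.

The base $S$ is not a surface, by Theorem~\ref{theorem:odd}. Every connected double cover of $M$ is a Seifert manifold with non-zero Euler number over the sphere, with multiplicities $(2,4,4)$, $(2,2,2,2)$, $(2,3,6)$ or $(3,3,3)$. So $M$ and its double covers are rational homology spheres, and none of them is a torus bundle over a circle. By Theorem~\ref{theorem:Kollar}(1), $S$ is not a curve.

Thus $X^*$ is a terminal Fano threefold. These form a bounded family over $\C$ by \cite{KMMT}. So a fixed multiple of $-K_{X^*}$ embeds $X^*$ over $\R$, with bounded degree, in a projective space of bounded dimension. By semialgebraic triviality \cite[Theorem~9.3.2]{BCR}, there are only finitely many possibilities for the homeomorphism type of $X^*(\R)$, and hence for $M$. \qed

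\medskip

A Nil manifold with multiplicities $(2,2,2,2)$ is doubly covered by a torus bundle, so this proof does not exclude del Pezzo fibrations for the third series. We also do not know whether any odd manifold arises from a Fano threefold.

\begin{question}
Is there an odd Nil manifold that is the real locus of a smooth projective geometrically rational threefold?
\end{question}

\appendix

\section{Azumaya algebras}
\label{section:appendix}

We keep the notation of Section~\ref{section:Euclidean}, except that $o\in T(\R)$ is now any point fixed by $\Gamma$. Let $\A$ be a $\Gamma$-algebra, with fibre $\End(V)$ at $o$. We say that $\A$ is \emph{linear at $o$} if the action of $\Gamma$ on this fibre comes from a linear action on $V$. This is automatic when $m$ is odd.

\begin{proposition}
\label{proposition:twisting}
Let $d\in\Z$. Suppose that $d$ is even or that $\A$ is linear at $o$. Then there is a $\Gamma$-algebra $\BB$ such that $\BB\otimes K\simeq\A\otimes K$ equivariantly, and
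$$
c(\BB)=c(\A)+2d[o].
$$
Moreover, if a class $c\in\Pict(B)$ is represented, as a real plane bundle, by a $\Gamma$-equivariant projective $\OO$-module of rank $2$, then so is $c+d[o]$ for every $d\in\Z$.
\end{proposition}

The proof rests on the classical principle that a topological bundle stably isomorphic to an algebraic one is itself algebraic, cf.\ \cite[Chapter~12]{BCR}.

\begin{proof}
By a \emph{bundle} we mean a topological $\Gamma$-equivariant vector bundle of left $\A$-modules on $T(\R)$. We call it \emph{algebraic} if it comes from a finitely generated $\Gamma$-equivariant $\A$-module that is projective over $\OO$.

\smallskip\noindent\emph{Step 1: the topological bundle.}
Choose a small invariant disc $D$ around $o$. Choose an analytic complex coordinate $x$ on $D$ and a generator $\gamma\in\Gamma$ such that $\gamma$ multiplies $x$ by $e^{2\pi i/m}$. Over $D$, we identify $\A$ equivariantly with $\End(V)$, where $\gamma$ acts as conjugation by a rotation of $V$. Every bundle $F$ over $D$ then has the form $V\otimes F^\flat$, and $\gamma$ induces an operator $g$ on $F^\flat$.

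Let $W_l$ be the plane $\C$ on which $g$ acts as $e^{\pi il/m}$. Then $\A^\flat=V^*=W_j$ for some $j$, and $g^m=(-1)^j$ on every $F^\flat$. By a \emph{representation} we mean a real vector space with an operator $g$ that satisfies this relation. If $\A$ is linear at $o$, we choose the rotation so that $j$ is even. Otherwise $j$ is odd, and both $m$ and $d$ are even.

Let $E$ be the bundle obtained by gluing $\A\vert_{T(\R)\setminus\{o\}}$ to $D\times(V\otimes W_{j+2d})$ along the map $x^d\colon W_j\to W_{j+2d}$. The circle bundle of $\End_\A(E)$ is $\p(E^\flat)$. It is obtained from that of $\A$ by regluing along $x^{2d}$, so its class is $c(\A)\pm2d[o]$. We may ignore the sign, since the hypothesis is symmetric in $\pm d$. We will show that $E$ is algebraic.

\smallskip\noindent\emph{Step 2: modules of finite length.}
Let $W$ be a representation. Consider $V\otimes W$ as an equivariant $\A$-module supported at $o$. As $\OO$ is regular of dimension two, it has a resolution
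$$
0\to F_2\to F_1\to F_0\to V\otimes W\to0
$$
by equivariant $\A$-modules that are projective over $\OO$. A topological splitting gives an isomorphism of bundles
$$
\varphi_W\colon F_0\oplus F_2\longrightarrow F_1\qquad\text{over }T(\R)\setminus\{o\}.
$$
Over the ring of analytic germs at $o$, the resolution is the direct sum of a Koszul complex and a split exact complex. So, up to homotopy near $o$, the map $\varphi_W^\flat$ is the direct sum of an isomorphism defined at $o$ and the map
\begin{equation}
\label{equation:Koszul}
\mathrm{id}\otimes x\colon W\otimes W_0\longrightarrow W\otimes W_2.
\end{equation}
The same construction applies to the simple module supported on a free orbit of real points. There the singular summand is the multiplication of $\C$ by a local coordinate.

Among virtual representations, we have
$$
W_l\otimes(W_2-W_0)=(W_{l+2}-W_l)-(W_l-W_{l-2}),\qquad W_1=W_{-1}.
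$$
Starting from $W_2-W_0$ if $j$ is even, and from $W_1-W_{-1}=0$ if $j$ is odd, we find by induction representations $W'$ and $W''$ such that
$$
W_{j+2d}-W_j=(W'-W'')\otimes(W_2-W_0).
$$
Take the direct sum of the gluing map $\A\to E$, the maps $\varphi_{W'}^{-1}$ and $\varphi_{W''}$, and the identity of $\A\otimes\R[\Gamma]^{\oplus2}$. We get algebraic bundles $P$ and $Q$ and an isomorphism
$$
\varphi\colon P\longrightarrow E\oplus Q\qquad\text{over }T(\R)\setminus\{o\},
$$
such that $P$ and $E\oplus Q$ have isomorphic fibres at $o$. So there is also an isomorphism $\psi\colon P\to E\oplus Q$ over $D$. The rank $r$ of $P^\flat$ is at least $3$.

\smallskip\noindent\emph{Step 3: orientations.}
We claim that $\psi$ can be chosen so that $(\psi^{-1}\varphi)^\flat$ has positive determinant on $\partial D$.

If $j$ is even, the fibre of $P^\flat$ at $o$ contains a trivial representation of dimension one. We can change the sign of the determinant by composing $\psi$ with a reflection.

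If $j$ is odd, then $J=g^{m/2}$ is a complex structure on every representation. It orients every $F^\flat$ over $D$, and isomorphisms defined at $o$ preserve these orientations. The map $x^d\colon W_j\to W_{j+2d}$ commutes with $J$, because $d$ is even. The map \eqref{equation:Koszul} anticommutes with $J$, but it acts between complex spaces of even dimension $\dim_\R W$. So both maps preserve orientations, and the claim follows.

\smallskip\noindent\emph{Step 4: the last obstruction.}
We now try to interpolate between $\psi$ near $o$ and $\varphi$ near $\partial D$. This is an extension problem over the quotient of an annulus by $\Gamma$, for a fibre bundle with connected fibre $\GL_r^+(\R)$. So it can be solved outside one free orbit, where an obstruction in $\pi_1(\GL_r^+(\R))=\Z/2$ remains.

If the obstruction is non-zero, we add the isomorphism that Step~2 associates with the simple module supported on this orbit. Its own obstruction is the generator of $\pi_1(\GL_2^+(\R))$, so the obstruction for the sum vanishes. In both cases, after enlarging $P$ and $Q$ if necessary, we obtain $P\simeq E\oplus Q$ over all of $T(\R)$.

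\smallskip\noindent\emph{Step 5: approximation.}
The projection $P\to Q$ is a continuous section of the algebraic vector bundle $\Hom_\A(P,Q)$. By the Stone--Weierstrass theorem and averaging over $\Gamma$, it can be approximated by an equivariant algebraic homomorphism. A close approximation is surjective, and its kernel is isomorphic to $E$. So $E$ is algebraic.

Put $\BB=\End_\A(E)^{\mathrm{op}}$. By Galois descent, $E\otimes K$ and $\A\otimes K$ come from modules of the same dimension over the central simple algebra $(\A\otimes K)^\Gamma$. Hence they are equivariantly isomorphic, and so are $\BB\otimes K$ and $\A\otimes K$.

For the last assertion, let $\mathcal{V}$ be the given module. The algebra $\A=\End(\mathcal{V})$ is linear at $o$, and the module $\Hom_\A(E,\mathcal{V})$ has class $c\pm d[o]$.
\end{proof}

\end{document}
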